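\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Completeness in dimension two and Levi corank one]{Kobayashi completeness of pseudoconvex domains: dimension two and Levi corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every bounded pseudoconvex domain in $\C^2$ with $C^{1,\alpha}$ boundary is Kobayashi complete. In $\C^N$, a smoothly bounded pseudoconvex domain is Kobayashi complete whenever its Levi form has corank at most one at each boundary point of infinite type. This extends Edigarian's theorem on domains of finite type, and the bound on the corank cannot be raised. The Carath\'eodory distance behaves differently: we construct a smoothly bounded pseudoconvex domain in $\C^2$ for which it is incomplete.
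\end{abstract}
\maketitle

\section{Introduction}
It is an old problem whether pseudoconvexity and smoothness of the boundary make the invariant distances of a bounded domain complete; see \cite{PZ} for the Kobayashi distance and \cite[Conjecture~1]{E14} for the Carath\'eodory distance. Both are complete on strongly pseudoconvex domains \cite{Graham} and on domains of finite type in $\C^2$ \cite{BF}. Edigarian \cite[Theorem~1.1]{E} recently proved that smoothly bounded pseudoconvex domains of finite D'Angelo type in $\C^N$ are Kobayashi complete. He also found a smoothly bounded pseudoconvex domain in $\C^3$ for which neither distance is complete \cite[Theorem~1.3]{E}. Both problems thus remained open in dimension two.

We settle them. For the Kobayashi distance no type condition is needed, and very little smoothness.

\begin{theorem}\label{thm:two}
Let $\alpha>0$. Every bounded pseudoconvex domain $\Omega\subset\C^2$ with $C^{1,\alpha}$ boundary is Kobayashi complete. More precisely, for fixed $P_0\in\Omega$ and $P$ near $\partial\Omega$,
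\begin{equation}\label{eq:rate}
k_\Omega(P_0,P)\ge c\log\log\log\frac1{\delta_\Omega(P)}-C.
\end{equation}
\end{theorem}

Some regularity is necessary, since there is an incomplete bounded pseudoconvex balanced domain in $\C^2$ with continuous Minkowski function \cite{Ebal}. The same proof extends the finite-type theorem in every dimension.

\begin{theorem}\label{thm:corank}
Let $\Omega\subset\C^N$, $N\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. If the Levi form has rank at least $N-2$ at every boundary point of infinite D'Angelo type, then $\Omega$ is Kobayashi complete.

If the rank is at least $N-2$ at every boundary point, then $C^{2,\alpha}$ regularity suffices, and \eqref{eq:rate} holds.
\end{theorem}

For no $N\ge3$ can $N-2$ be replaced by $N-3$. Indeed, let $\{|w|^2+\varrho(s,t)<1\}$ be the example of \cite{E}, in which $\varrho$ is plurisubharmonic. The domain $\{|w|^2+|y|^2+\varrho(s,t)<1\}$, $y\in\C^{N-3}$, is smoothly bounded and pseudoconvex, and its Levi rank is at least $N-3$ everywhere. It is incomplete because its slice $y=0$ is.

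For the Carath\'eodory distance, the dimension of the counterexample in \cite{E} can be lowered to two.

\begin{theorem}\label{thm:car}
There is a bounded Hartogs domain in $\C^2$ with $C^\infty$ boundary and a global smooth plurisubharmonic defining function whose Carath\'eodory distance is incomplete.
\end{theorem}

By Theorem~\ref{thm:two} this domain is Kobayashi complete. Its construction uses deep logarithmic wells of small mass, a device that goes back to Sibony \cite{Sibony}; see also \cite{FS,Ebal}.

The proof of completeness in \cite{E} integrates a lower bound for the Kobayashi--Royden metric in the normal direction. Without finite type, the known bounds of this kind \cite{Fu,PZ} are too weak to give completeness; compare also \cite{FL}. We follow a different quantity along a path. Let $s(p,\lambda)$ be the largest radius of a holomorphic graph through $p$ which stays within $O(\lambda)$ of the boundary. This is an analogue of Catlin's tangential radius \cite{Catlin}, and $C^{1,\alpha}$ regularity gives $s\gtrsim\lambda^{1/(1+\alpha)}$. Suppose that a very short path moves far away from the boundary. We show that the Levi form must then be concentrated near the path on many separate scales. Each such scale gives a plurisubharmonic function with small support, and the Denjoy--Carleman--Ahlfors inequality turns these functions into a bound for the size of analytic discs. It follows that $s$ grows almost linearly in $\lambda$ along the path. Starting from the lower bound above, $s$ would then exceed the diameter of the domain.

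We do not know whether Theorem~\ref{thm:two} holds for $C^1$ or Lipschitz boundaries, and we do not claim that \eqref{eq:rate} is sharp. Carath\'eodory completeness for finite type in dimension at least three is not addressed here.

Section~\ref{sec:leaves} introduces the graphs, which we call leaves. Section~\ref{sec:model} approximates the domain near a leaf by a rigid one, and Section~\ref{sec:conf} bounds the size of analytic discs. Theorems~\ref{thm:two} and~\ref{thm:corank} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:car} in Section~\ref{sec:car}.

The unit disc is $\D$, and $D(a,R)=a+R\D$. We denote by $k_\Omega$, $c_\Omega$, $\kappa_\Omega$ and $\delta_\Omega$ the Kobayashi and Carath\'eodory distances, the Kobayashi--Royden metric and the distance to the boundary. Paths are piecewise $C^1$. By Royden's theorem, $k_\Omega$ is the integrated form of $\kappa_\Omega$. The letters $c$ and $C$ stand for positive constants whose values may vary.

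\section{Approximate leaves}\label{sec:leaves}
\subsection{The local setting}
Let $\Omega\subset\C^N$ be bounded and pseudoconvex, and fix $0<\alpha<1$. Call $q\in\partial\Omega$ \emph{admissible} if either
\begin{itemize}
\item[(a)] $N=2$ and $\partial\Omega$ is $C^{1,\alpha}$ near $q$, or
\item[(b)] $N\ge3$, $\partial\Omega$ is $C^{2,\alpha}$ near $q$, and the Levi rank at $q$ is at least $N-2$.
\end{itemize}
Fix such a point, and local coordinates $(z,y,w)\in\C\times\C^{N-2}\times\C$ centered at $q$ in which
\[
\Omega=\{r<0\},\qquad r=\Ree w+\psi(z,y,\Imm w),\qquad \psi(0)=0,\quad\nabla\psi(0)=0.
\]
In case (a) there is no variable $y$, and all terms involving it are omitted. In case (b) we take the Levi form positive definite on the $y$-space. After adding a holomorphic quadratic form to $w$, the real Hessian of $\psi$ in $(y,\Imm w)$ is then positive definite at $0$.

Choose a coordinate ball $B$ about $0$, of radius less than $1/2$, so small that this positivity persists on $3B$ and $|\nabla\psi|\le1/100$ there. Put $\ell=r_y/r_w$. For points $P=(z,y,w)$ and $P_0=(z,y_0,w_0)$ of $2B$, let $W_*=w-w_0+\ell(P_0)\cdot(y-y_0)$. Taylor's formula gives
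\begin{equation}\label{eq:base}
\begin{gathered}
\Ree W_*-\tfrac1{10}|W_*|+c|y-y_0|^2\le r(P)-r(P_0),\\
|r(P)-r(P_0)|\le C(|W_*|+|y-y_0|^2).
\end{gathered}
\end{equation}

The \emph{depth} of $P\in\Omega\cap B$ is $|r(P)|$. It is comparable to the distance $\delta$ to the boundary of $\Omega\cap3B$. Fix $S_0>0$ very small compared with $B$, and let $\Omega_1$ be the part of $\Omega$ in the ball of radius $S_0/10$ about $0$. A \emph{disc at $P$} is a holomorphic map $f:2\D\to\Omega_1$ with $f(0)=P$. Paths lie in $\Omega_1$, and their length is measured in the metric $2\kappa_{\Omega_1}$ defined by these discs. Since $\Omega$ is bounded, Cauchy's estimates give
\begin{equation}\label{eq:loc}
\kappa_{\Omega_1}\le C\kappa_\Omega\quad\text{near }q.
\end{equation}

Throughout, $u$ is a sufficiently large parameter and
\[
e^{-u}\le\lambda\le e^{-\log^2u}.
\]
Constants do not depend on $u$ or $\lambda$. We fix an integer $b\ge2$ large enough for Lemma~\ref{lem:depth} and Corollary~\ref{cor:follow} below. The first of these is a version of a depth bound proved in \cite[Remark~2.7]{E} under a power estimate.

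\begin{lemma}\label{lem:depth}
If $f:2\D\to\Omega\cap B$ is holomorphic and $|r(f(0))|\le\lambda$, then $|r\circ f|\le\lambda u^b$ on $\overline\D$.
\end{lemma}

\begin{proof}
The domain $\Omega\cap3B$ is bounded, pseudoconvex and Lipschitz. By Harrington's theorem \cite{Har}, it carries a plurisubharmonic function $-v$ with $v\asymp\delta^\eta$ for some $\eta>0$. Suppose that $|r(f(\zeta_0))|=M\ge\lambda$ with $|\zeta_0|\le1$. By Cauchy's estimates, $|r\circ f|\ge M/2$ on $D(\zeta_0,cM)$. The harmonic measure of this disc in $2\D$, seen from $0$, is at least $c/u$. As $v\circ f$ is positive and superharmonic, $\lambda^\eta\ge cM^\eta/u$.
\end{proof}

We shall often use Koebe's estimates in the following form. If $g:\D\to\C\setminus[M,\infty)$ is holomorphic, then
\begin{equation}\label{eq:koebe}
|g'(0)|\le4|g(0)-M|,\qquad |g(\zeta)-M|\le\frac{4|g(0)-M|}{(1-|\zeta|)^2}.
\end{equation}

\subsection{Leaves and their support functions}
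Let $p\in\Omega_1$ have depth at most $\lambda$, and put $a=z(p)$. A \emph{$\lambda$-leaf at $p$ of radius $S\le S_0$} is the graph of a holomorphic map $h=(h_y,h_w)$ on $D(a,S)$ which passes through $p$ and lies in $B\cap\{|r|\le2\lambda\}$. Let $s(p,\lambda)$ be the supremum of the radii of such leaves. It is nondecreasing in $\lambda$. The complex tangent line on which $y$ is constant shows that
\begin{equation}\label{eq:trivial}
s(p,\lambda)\ge c\lambda^{1/(1+\alpha)}.
\end{equation}

Consider a leaf with $S\ge\lambda$. Then $|r(a,h(z))-r(p)|\le CS$. By \eqref{eq:base} with $P_0=p$, the function $W_*(a,h(z))$ omits a ray $[CS,\infty)$. Thus \eqref{eq:koebe} and \eqref{eq:base} give
\begin{equation}\label{eq:diam}
|h(z)-h(a)|\le C\sqrt S\,(1-|z-a|/S)^{-2}.
\end{equation}
Put $D'=D(a,(1-u^{-2})S)$.

\begin{lemma}\label{lem:support}
There is a holomorphic map $\ell_0$ on $D'$ with $|\ell_0(z)-\ell(z,h(z))|\le\sqrt\lambda\,u^C$. Put
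\[
\xi=y-h_y(z),\qquad W_0=w-h_w(z)+\ell_0(z)\cdot\xi.
\]
On the part of $B$ over $D'$,
\begin{equation}\label{eq:support}
\Ree W_0-\tfrac1{10}|W_0|+c|\xi|^2\le r+\lambda u^C,\qquad
|r|\le C(|W_0|+|\xi|^2)+\lambda u^C.
\end{equation}
In particular, where $r\le2\lambda$, the function $W_0$ omits a ray $[\lambda u^C,\infty)$, and $|\xi|^2+|r|\le C|W_0|+\lambda u^C$.
\end{lemma}

\begin{proof}
Only case (b) requires the construction of $\ell_0$. Let $H(z)=(z,h_y(z),h_w(z)-3\lambda)$, so that $\delta\circ H\asymp\lambda$. The function $\Phi=-\log\delta$ is $C^2$ and plurisubharmonic near the image of $H$. The subharmonic function $\varphi=\Phi\circ H$ has bounded oscillation, so $\int_{D'}\varphi_{z\bar z}\le Cu^4$.

Let $\tilde\ell=(\delta_y/\delta_w)\circ H$ and $Z_j=\partial_{y_j}-\tilde\ell_j\partial_w$. Since $Z_j\delta=0$ along $H$, the Levi form of $\Phi$ satisfies
\[
\LL_\Phi(Z_j,Z_j)\le\frac C\lambda,\qquad
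\LL_\Phi(Z_j,H')=-\frac{\delta_w}{\delta}\,\partial_{\bar z}\tilde\ell_j,\qquad
\LL_\Phi(H',H')=\varphi_{z\bar z}.
\]
The Cauchy--Schwarz inequality yields $\int_{D'}|\partial_{\bar z}\tilde\ell|^2\le C\lambda u^4$. Also $|\partial_{\bar z}\tilde\ell|\le C|H'|\le e^{2u}$ on $D'$. Splitting the Cauchy transform of $\partial_{\bar z}\tilde\ell$ over $D'$ at distance $e^{-3u}$ from the pole, we see that it is bounded by $\sqrt\lambda\,u^C$. Subtract it from $\tilde\ell$ to obtain $\ell_0$. The Lipschitz maps $\delta_y/\delta_w$ and $\ell$ agree on the boundary, so $|\tilde\ell-\ell(z,h(z))|\le C\lambda$.

Now \eqref{eq:support} follows from \eqref{eq:base} with $P_0=(z,h(z))$, because $|W_*-W_0|\le\sqrt\lambda\,u^C|\xi|$.
\end{proof}

\subsection{Paths that follow a leaf}
For $P\in\Omega_1$ and $R>0$, let $\rho(P,R)$ be the largest $\tau\le1$ such that
\[
|z\circ f-z(P)|\le R\quad\text{on }\tau\D\quad\text{for every disc $f$ at }P.
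\]
This function is nondecreasing in $R$. By the Schwarz lemma, $\rho(P,R)/R$ is nonincreasing in $R$.

\begin{lemma}\label{lem:path}
Let $\gamma$ be a path from $p$ of length at most $\tau/6$. Suppose that $\rho(P,R)\ge\tau$ at all points $P$ of $\gamma$ with $|z(P)-a|\le R$. Then $|z-a|\le R$ on $\gamma$.

Suppose also that $F$ is holomorphic near the sets $f(\tau\D)$, where $f$ is any disc at a point of $\gamma$, and omits $[M,\infty)$ on them. If $|F(p)|\le M$, then $|F|\le5M$ on $\gamma$.
\end{lemma}

\begin{proof}
While $|z-a|\le R$, the speed of $z$ with respect to arc length is at most $R/\tau$. By \eqref{eq:koebe}, the speed of $\log|F-M|$ is at most $4/\tau$.
\end{proof}

\begin{corollary}\label{cor:follow}
Fix a $\lambda$-leaf at $p$ of radius $S\ge\lambda$. Let $\gamma$ be a path from $p$ of length $t$, with $\rho(P,S/4)\ge6t$ at all its points. Then every $P\in\gamma$ satisfies
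\[
|W_0(P)|\le\lambda u^b,\qquad |r(P)|\le\lambda u^b,\qquad s(P,\lambda u^b)\ge S/2.
\]
\end{corollary}

\begin{proof}
Lemma~\ref{lem:path} with $R=S/4$ and $F=W_0$ gives $|z(P)-a|\le S/4$ and $|W_0(P)|\le\lambda u^C$. By Lemma~\ref{lem:support}, $|\xi(P)|^2+|r(P)|\le\lambda u^C$. The graph $\{\xi=\xi(P),\ W_0=W_0(P)\}$ over $D(z(P),S/2)$ lies in $B$ by \eqref{eq:diam}, and is the required leaf by \eqref{eq:support}.
\end{proof}

\section{A rigid model near a leaf}\label{sec:model}
In this section we fix a $\lambda$-leaf at $p$ whose radius satisfies
\[
\lambda\le S\le e^{-\log^2u}.
\]
Put
\[
\theta=\alpha/1000,\qquad \eps=S^\theta,\qquad T=\lambda\eps^{-10},\qquad D''=D(a,(1-u^{-1})S).
\]
Note that $1/\eps$ exceeds every fixed power of $u$.

\begin{lemma}\label{lem:model}
Over a neighborhood of $\overline{D''}$ there are holomorphic coordinates $(z,Y,W)$, with $Y(p)=0$ and $W(p)=0$, and a smooth subharmonic function $\phi(z)$, with $|\phi|\le\lambda/\eps$ and $\Delta\phi\le e^{Cu}$, such that
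\[
\hat r=\Ree W+|Y|^2+\phi(z)
\]
satisfies $|r-\hat r|\le\eps^{10}\lambda$ on the tube
\[
\TT=\{z\in D'',\ |W|\le T,\ |Y|^2\le2T\}\subset B.
\]
Every point of $B$ over $D''$ with $r\le2\lambda$ and $|W_0|\le\lambda/\eps$ lies in $\TT$ and satisfies $|W|\le\lambda\eps^{-2}$.
\end{lemma}

\begin{proof}
We shrink $D'$ several times, each time by $u^{-2}S$.

\step{Step 1: freezing the coefficients.}
By \eqref{eq:diam}, the part of the leaf over $D'$ has diameter at most $S^{1/3}$. In case (b), the quadratic Taylor term of $r$ at $p$, restricted to the vectors $(0,\xi,-\ell(p)\cdot\xi)$, is positive definite. Write it as $|L\xi|^2+\Ree Q(\xi)$, with $Q$ a holomorphic quadratic form and $L$ a linear map with bounded inverse. Put
\[
Y_1=L\xi,\qquad W_1=2r_w(p)W_0+Q(\xi),\qquad T_1=\lambda\eps^{-150}.
\]
Expand $r$ about $(z,h(z))$ in the variables $(y,w)$. For $|W_1|,|Y_1|^2\le3T_1$, replacing $r_w$ and the second-order coefficients by their values at $p$ costs $O(T_1S^{\alpha/3})$. The Taylor remainder and the quadratic terms containing $W_0$ obey the same bound. Hence
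\begin{gather*}
r=\Ree W_1+g(z,Y_1)+O(\lambda\eps^{180}),\\
g(z,Y_1)=r(z,h(z))+\Ree(A(z)\cdot Y_1)+|Y_1|^2.
\end{gather*}
Here $A\cdot Y_1=2r_w\,(\ell-\ell_0)\cdot\xi$, with $r_w$ and $\ell$ evaluated on the leaf. Thus $|A|\le\sqrt\lambda\,u^C$.

\step{Step 2: pseudoconvexity.}
For $|Y_1|^2<\lambda\eps^{-50}$, let $d(z,Y_1)$ be the distance in the $W_1$-plane from $-T_1$ to the complement of $\Omega$. Then $d=T_1-g+O(\lambda\eps^{180})$. By the Hartogs lemma, $-\log d$ is plurisubharmonic. Therefore $g$ differs by $O(\lambda\eps^{50})$ from the plurisubharmonic function $-T_1\log(d/T_1)$.

\step{Step 3: completing the square.}
Take $Y_1$ constant with $|Y_1|=\sqrt\lambda\,\eps^{-24}$. By Step~2, both functions $\pm\Ree(A\cdot Y_1)$ are within $3\lambda$ of subharmonic functions. Thus $A$ differs from its Poisson integral by $O(\sqrt\lambda\,\eps^{24})$. Write that integral as $A_1+\overline{A_2}$, with $A_1,A_2$ holomorphic and $A_2(a)=0$. On a smaller disc, $|A_1|+|A_2|\le\sqrt\lambda\,u^C$. Put
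\[
Y=Y_1+A_2/2,\qquad W=W_1+A_1\cdot Y_1,\qquad \phi_0=r(z,h(z))-|A_2|^2/4.
\]
Then $r=\Ree W+|Y|^2+\phi_0+O(\lambda\eps^{19})$ on $\TT$.

Restrict the plurisubharmonic function of Step~2 to the graph $Y_1=-A_2/2$, and subtract $\Ree(A_1\cdot Y_1)$. We get a subharmonic function within $O(\lambda\eps^{19})$ of $\phi_0$. Since $\phi_0$ has Lipschitz constant at most $e^{Cu}$, mollification at a scale $e^{-C'u}$ gives $\phi$. The last assertion follows from Lemma~\ref{lem:support} and the formulas for $Y$ and $W$.
\end{proof}

Let $\mu=\Delta\phi/2\pi$. Its density is at most $e^{Cu}$, and $\eps^2\lambda\ge e^{-2u}$. So if $\nu\le\mu$ is a positive measure on $D''$ of mass at most $m$, where $m\ge\eps^2\lambda$, then
\begin{equation}\label{eq:potential}
0\le\int\log\frac1{|z-x|}\,d\nu(x)\le Cmu,\qquad z\in D''.
\end{equation}
The same bound holds for the Green potential of $\nu$ in any subdomain of $D''$.

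The next two lemmas express a dichotomy. Where $\mu$ is small there is a leaf, and where it is large there is a plurisubharmonic function with small support.

\begin{lemma}\label{lem:light}
Let $\max\{\eps^2\lambda,|r(p)|\}\le m\le\lambda$ and $D(a,R)\subset D''$, and suppose that $\mu(D(a,R))\le m$. Then on $D(a,R)$ we have $\phi=\Ree H-G$, where $H$ is holomorphic, $|H(a)|\le Cmu$ and $0\le G\le Cmu$. Moreover,
\[
s(p,Cmu)\ge(1-u^{-1})R.
\]
\end{lemma}

\begin{proof}
Let $G$ be the potential \eqref{eq:potential} of $\mu|_{D(a,R)}$. Then $\phi+G=\Ree H$ with $H(a)$ real, and $|\phi(a)|=|\hat r(p)|\le2m$. On $D(a,(1-u^{-1})R)$ we have $|H-H(a)|\le u^C\lambda/\eps\le T$. Hence the graph $Y=0$, $W=H(a)-H(z)$ over this disc lies in $\TT$. On it $\hat r=H(a)-G=O(mu)$.
\end{proof}

\begin{lemma}\label{lem:heavy}
Let $U\Subset D''$ be a disc or an annulus. Let $\nu\le\mu$ have compact support in $U$ and mass at most $\lambda$, and let $G$ be its Green potential in $U$. There is a continuous plurisubharmonic function $V\ge0$ on $\Omega\cap B$ which vanishes unless $z\in U$. Over $U$ it satisfies $V\le G(z)$, and
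\[
V\ge G(z)-|r|-\eps^3\lambda\qquad\text{where }|W_0|\le\lambda/\eps.
\]
\end{lemma}

\begin{proof}
Since $\phi+G$ is subharmonic on $U$, the function
\[
v=\hat r+G+\eps^6\Ree\Bigl(W+\frac{W^2}{2T}\Bigr)-\eps^4\lambda
\]
is plurisubharmonic on the part of $\TT$ over $U$. On $\Omega\cap\TT$ we have $\hat r\le\eps^{10}\lambda$, so $x=\Ree W$ lies in $[-T,2\lambda/\eps]$. Thus
\[
\Ree\Bigl(W+\frac{W^2}{2T}\Bigr)=x+\frac{x^2}T-\frac{|W|^2}{2T}\le\frac{3\lambda}\eps-\frac{|W|^2}{2T}.
\]
It follows that $v\le G-\eps^4\lambda/2$, so $v<0$ for $z$ near $\partial U$. Where $|W|=T$ we have $v\le C\lambda u-\eps^6T/4<0$. The face $|Y|^2=2T$ does not meet $\Omega$. Hence $\max\{v,0\}$ extends by zero to a plurisubharmonic function $V$ on $\Omega\cap B$. The lower bound follows from the last assertion of Lemma~\ref{lem:model}.
\end{proof}

\section{Confinement of analytic discs}\label{sec:conf}
We need two classical tools. The first is the Denjoy--Carleman--Ahlfors inequality.

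\begin{lemma}\label{lem:dca}
Let $k\ge2$, and let $v_1,\dots,v_k\ge0$ be continuous subharmonic functions near $\overline\D$ with $v_iv_j=0$ for $i\ne j$. Put $M_j(\tau)=\max_{|\zeta|\le\tau}v_j$. If $0<\tau\le1$ and all $M_j(\tau)$ are positive, then
\[
\prod_{j=1}^k\frac{M_j(1)}{M_j(\tau)}\ge c_k\tau^{-k^2/2}.
\]
\end{lemma}

\begin{proof}
We may assume $\tau<1/4$. For $x>\tau$, let $\vartheta_j(x)$ be the angular measure of $\{v_j>0\}$ on $|\zeta|=x$. By the maximum principle each of these sets is nonempty, so none is the whole circle. Tsuji's inequality \cite[Theorem~III.67]{Tsuji} gives
\[
M_j(\tau)\le CM_j(1)\exp\Bigl(-\pi\int_{2\tau}^{1/2}\frac{dx}{x\vartheta_j(x)}\Bigr).
\]
Since $\sum\vartheta_j\le2\pi$, we have $\sum1/\vartheta_j\ge k^2/2\pi$.
\end{proof}

The second tool describes hulls of compact sets $E\subset\partial\D\times\C^n$. Suppose that all fibers of $E$ are convex \cite{AW,Sl86}, or that $n=1$ and all fibers are simply connected continua \cite{Sl89}. Then the polynomial hull of $E$ is the union of $E$ and of graphs of bounded holomorphic maps on $\D$, whose cluster sets over $\partial\D$ lie in $E$.

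Put $L(R)=\min\{u,\log^2(1/R)\}$.

\begin{proposition}\label{prop:conf}
Let $P\in\Omega_1$ and $|r(P)|\le\lambda\le e^{-\sqrt u}$. If $s(P,\lambda u^b)\le R\le S_0$, then
\[
\rho(P,R)\ge c/L(R).
\]
\end{proposition}

\begin{proof}
Let $f$ be a disc at $P$, and put $a=z(P)$ and $s=s(P,\lambda u^b)$. We may assume $R<S_0/5$, as otherwise $\rho(P,R)=1$.

\step{Step 1: the bound $c/\log^2(1/R)$.}
Let $O$ be the component of $\{\zeta\in\D:|z\circ f-a|<3R\}$ containing $0$. Suppose that $O\Subset\D$. With $\sigma=S_0/10$ and a small $\eta>0$, the set $f(\partial O)$ is contained in
\[
E=\{|z-a|=3R,\ |y|\le\sigma,\ |\Imm w|\le\sigma,\ \Ree w\ge-\sigma,\ r\le-\eta\}.
\]
The fibers of $E$ are closed Jordan regions in case (a) and convex in case (b). Since $P$ is in the hull of $E$, it lies on a holomorphic graph over $D(a,3R)$ with cluster set in $E$. Translate this graph by $-\tau$ in the variable $w$, where $0\le\tau\le\sigma$. The cluster sets stay in a compact subset of $\Omega\cap B$, and the last translate lies in $\Omega\cap B$. By the continuity principle, so does the original graph. Lemma~\ref{lem:depth} now gives $s\ge3R/2$, a contradiction.

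Hence $O$ reaches the unit circle. Beurling's projection theorem gives
\[
\log\frac{|z(f(\zeta))-a|}{3R}\le C|\zeta|^{1/2}\log\frac1R.
\]
Thus $\rho(P,6R)\ge c/\log^2(1/R)$, and the Schwarz lemma removes the factor $6$.

\step{Step 2: choice of a leaf.}
It remains to prove $\rho(P,s)\ge c/u$. By Step~1 we may assume that $X=\log(1/s)$ exceeds $\sqrt u$. Note that $X\le u$. Put
\[
\eta=X/u,\qquad\lambda_j=\lambda u^bs^{-j\theta/2},\qquad s_j=s(P,\lambda_j).
\]
Let $J$ be the largest index with $\lambda_J\le s$. Then $J\le2/(\theta\eta)$, and \eqref{eq:trivial} gives
\[
s_J\ge c\,s^{(1+\theta/2)/(1+\alpha)}>e^{2/\theta}s\ge(1+\eta)^Js.
\]
So there is a first $j<J$ with $s_{j+1}>(1+\eta)s_j$, and for this index $s\le s_j\le Cs$. We apply Section~\ref{sec:model} to a $\lambda_{j+1}$-leaf at $P$ of radius $(1+\eta)s_j$.

\step{Step 3: two subharmonic functions.}
Let $m=\lambda_j/(C_1u)$, where $C_1$ is the constant of Lemma~\ref{lem:light}. Then $m\ge\eps^2\lambda_{j+1}$ and $m\ge|r(P)|$. Since $\eta\ge u^{-1/2}$, that lemma and the definition of $s_j$ force
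\[
\mu\bigl(D(a,(1+\eta/4)s_j)\bigr)>m.
\]
Take $\nu\le\mu$ of mass $m$ on this disc. Apply Lemma~\ref{lem:heavy} with $U=D(a,R_1)$, where $R_1=(1+\eta/2)s_j$. We have $G(a)\ge c\eta m$, which is much larger than $\lambda+\eps^3\lambda_{j+1}$. Hence
\[
V(P)\ge c\eta m,\qquad V\le Cmu.
\]
The functions $v_1=V\circ f$ and $v_2=\log^+(|z\circ f-a|/R_1)$ have product zero, and $v_2\le X$. If $|z\circ f-a|$ reaches $2R_1$ on $|\zeta|\le\tau$, then Lemma~\ref{lem:dca} gives
\[
\tau^{-2}\le C\,\frac u\eta\,X=Cu^2.
\]
Thus $\rho(P,2R_1)\ge c/u$. Since $R_1\le Cs$, the proof is complete.
\end{proof}

\begin{corollary}\label{cor:compare}
There is $c_1>0$ with the following property. Let $\gamma$ be a path of length at most $c_1/u$ on which $|r|\le\lambda\le e^{-\sqrt u}$. For $P,P'\in\gamma$ and $R=s(P',\lambda u^{2b})$,
\[
s(P,\lambda u^b)\le4R,\qquad \rho(P,R)\ge c/L(R).
\]
\end{corollary}

\begin{proof}
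Let $s^*=\sup_{P\in\gamma}s(P,\lambda u^b)$, and choose a $\lambda u^b$-leaf of radius $S=s^*/2$ at some point of $\gamma$. By Proposition~\ref{prop:conf}, $\rho(P,S/4)\ge c/u$ on $\gamma$. If $c_1$ is small, Corollary~\ref{cor:follow} applies in both directions along $\gamma$ and gives $R\ge s^*/4$. Now use Proposition~\ref{prop:conf} and the Schwarz lemma again.
\end{proof}

\section{Kobayashi completeness}\label{sec:proof}
\subsection{Short paths force large leaves}
The following proposition is the main estimate. What matters in it is that the exponent $1-6\sigma$ can be taken close to $1$.

\begin{proposition}\label{prop:gain}
There is $c_2\in(0,c_1]$ such that the following holds for every $\sigma\in(0,1/10)$, every sufficiently large integer $K$, and all $u\ge u_0(\sigma,K)$. Let $|r(p)|\le\lambda\le e^{-2\sqrt u}$, and put $s_j=s(p,\lambda u^j)$. Suppose that a path $\gamma$ from $p$ of length $t\le c_2/u$ reaches depth $\lambda u^K$. Then one of the following holds:
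\begin{itemize}
\item[(i)] $s_K\ge u^{(1-6\sigma)K}s_0$;
\item[(ii)] $\log(1/s_0)\le2\log^2u$ and $s_K\ge u^{1/2}s_0$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $s_K<u^Ks_0$. Put $a=z(p)$ and $n=3b+1$. For $1\le j\le K$, let $\gamma_j$ be the part of $\gamma$ up to the first point of depth $\lambda u^j$.

\step{Step 1: the scales are separated.}
Let $0\le i\le K-n$, and take a $\lambda u^i$-leaf at $p$ of radius $s_i/2$. By Corollary~\ref{cor:compare} and the Schwarz lemma,
\[
\rho(P,s_i/8)\ge\frac{c\,s_i}{s_{i+n}L(s_{i+n})}\qquad\text{on }\gamma_{i+b+1}.
\]
If the right-hand side were at least $6t$, Corollary~\ref{cor:follow} would bound the depth on $\gamma_{i+b+1}$ by $\lambda u^{i+b}$, which is false. Therefore, if $c_2$ is small,
\begin{equation}\label{eq:sep}
s_i\le Ct\,L(s_{i+n})\,s_{i+n}\le s_{i+n}/100.
\end{equation}
If $s_K>e^{-\log^2u}$, then $\log(1/s_0)\le2\log^2u$ and $L(s_n)\le4\log^4u$. The first inequality in \eqref{eq:sep} then gives (ii).

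Assume from now on that $s_K\le e^{-\log^2u}$. Put $\Lambda=\lambda u^K$ and $S=s_K/2$. We use the notation of Section~\ref{sec:model} for a $\Lambda$-leaf at $p$ of radius $S$. In particular, $\eps^2\Lambda\le\lambda$.

\step{Step 2: the distribution of $\mu$.}
For $2\le i\le K-n$, Lemma~\ref{lem:light} gives $\mu(D(a,2s_i))>\lambda u^{i-2}$. For $0\le i\le K-n$, consider a $\lambda u^i$-leaf at $p$ of radius $s_i/2$. By Lemma~\ref{lem:support} and \eqref{eq:koebe}, its part over $D(a,s_i/4)$ satisfies $|W_0|\le\Lambda/\eps$, and so lies in $\TT$. On this part, $\hat r$ is a subharmonic function of $z$ with $|\hat r|\le3\lambda u^i$ and $\Delta\hat r\ge\Delta\phi$. Hence $\mu(D(a,s_i/8))\le C\lambda u^i$.

Let $R(m)$ be the smallest radius with $\mu(D(a,R(m)))=m$. We have shown that
\begin{equation}\label{eq:Rm}
s_{i-1}/8\le R(\lambda u^i)\le2s_{i+2},\qquad1\le i\le K-n-2.
\end{equation}

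Fix an integer $k>2/\sigma$, and put
\[
K'=K-(k+1)(2n+4),\qquad m_*=\lambda u^{K'+b+1}.
\]
For $l=1,\dots,k$ let $i=K-l(2n+4)$. The annulus between the radii $R(\lambda u^i)$ and $R(\lambda u^{i+1})$ has mass at least $\lambda u^{i+1}/2$, and is covered by at most $Cu$ dyadic annuli. So there is $x_l\in[s_{i-1}/8,2s_{i+3}]$ with
\[
\mu\{x_l\le|z-a|\le2x_l\}\ge m_*.
\]
By \eqref{eq:sep}, the annuli $U_l=\{x_l/2<|z-a|<4x_l\}$ are disjoint and lie in $\{2s_{K'+2}<|z-a|<S/4\}$. Apply Lemma~\ref{lem:heavy} in $U_l$ to a measure of mass $m_*$ on $\{x_l\le|z-a|\le2x_l\}$. We obtain functions $V_l\le Cm_*u$ with disjoint supports, such that
\begin{equation}\label{eq:Vl}
V_l\ge cm_*\quad\text{where }|z-a|=x_l,\ \ |W_0|\le\Lambda/\eps,\ \ |r|\le\lambda u^{K'+b}.
\end{equation}

\step{Step 3: discs stay in the tube.}
Let $P\in\gamma_{K'}$ satisfy $|z(P)-a|\le2s_{K'+2}$, and let $f$ be a disc at $P$. We claim that
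\begin{equation}\label{eq:tube}
f(u^{-\sigma}\D)\subset\TT\cap\{|z-a|\le S/4\}.
\end{equation}
For small $c_2$, Corollaries~\ref{cor:compare} and~\ref{cor:follow} give $|W_0(P)|\le\Lambda u^b$. Let $\tau\le1/4$ be maximal with $|z\circ f-a|\le S/4$ on $\tau\D$. By \eqref{eq:koebe}, $f$ maps $\frac\tau2\D$ into $\TT$. It therefore suffices to show that $\tau\ge c\,u^{-2/k}$, and we may assume $\tau<1/4$.

Since $|z\circ f-a|\le1$ on $\D$ and $S\ge e^{-u}$, the three circles theorem gives $|z\circ f-a|\le S/2$ on $(1+c/u)\tau\D$. By \eqref{eq:koebe},
\[
|W_0\circ f|\le\Lambda u^C\le\Lambda/\eps\qquad\text{on }\tau\overline\D.
\]
The depth there is at most $\lambda u^{K'+b}$ by Lemma~\ref{lem:depth}. The function $|z\circ f-a|$ takes each of the values $x_l$ on $\tau\overline\D$. So \eqref{eq:Vl} and Lemma~\ref{lem:dca}, applied to the functions $V_l\circ f$, give $(Cu)^k\ge c_k\tau^{-k^2/2}$. This proves \eqref{eq:tube}.

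\step{Step 4: an omitted value.}
Let $\lambda u\le m\le\lambda u^{K'-2}$, and put
\[
m'=mu^{1+\sigma},\qquad R_-=R(m),\qquad R_+=R(mu^{1+2\sigma}).
\]
Let $\gamma'\subset\gamma_{K'}$ be the part of $\gamma$ up to the first point of depth $m'$. Let $f$ be a disc at a point $P\in\gamma'$ with $|z(P)-a|\le R_-/4$. By \eqref{eq:Rm}, Step~3 applies to $f$.

On $u^{-\sigma}\D$ the function $\hat r\circ f$ is subharmonic and at most $m'$, and its value at $0$ is at least $-2m'$. By Jensen's formula, its Riesz mass on $O=\frac12u^{-\sigma}\D$ is at most $Cm'$. This mass dominates that of $\phi\circ z\circ f$, which in turn is at least $\mu(z(f(O)))$. Since $Cm'<\mu(D(a,R_+))$, the function $z\circ f$ omits on $O$ some value $\omega\in D(a,R_+)$.

The function $\log(S/|z\circ f-\omega|)$ is positive and harmonic on $O$. Its value at $0$ is at least $\log(S/2R_+)$. This number lies between $1$ and $K\log u+C$, by \eqref{eq:sep}, \eqref{eq:Rm} and the assumption $s_K<u^Ks_0$. Harnack's inequality gives
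\[
|z\circ f-\omega|\le4R_+\qquad\text{for }|\zeta|\le\frac{c\,u^{-\sigma}}{K\log u}.
\]
By the Schwarz lemma,
\[
\rho(P,R_-/4)\ge\tau_*:=u^{-2\sigma}R_-/R_+.
\]

\step{Step 5: the gain.}
Suppose that $t\le\tau_*/6$. Write $\phi=\Ree H-G$ on $D(a,R_-)$ as in Lemma~\ref{lem:light}, and put $F=W+H(z)$. Then $|F(p)|\le Cmu$, and on the part of $\Omega\cap\TT$ over $D(a,R_-)$,
\[
\Ree F=\hat r-|Y|^2+G\le Cmu.
\]
By Lemma~\ref{lem:path} and \eqref{eq:tube}, $|F|\le Cmu$ on $\gamma'$. The same identity then gives $-\hat r\le Cmu$ on $\gamma'$. This is impossible, since $\gamma'$ reaches depth $mu^{1+\sigma}$. Hence $t>\tau_*/6$, and so
\[
R(mu^{1+2\sigma})\ge u^{1-3\sigma}R(m),\qquad \lambda u\le m\le\lambda u^{K'-2}.
\]
Iterating from $m=\lambda u$ and using \eqref{eq:Rm}, we find
\[
s_K\ge R(\lambda u^{K'})\ge u^{(1-5\sigma)(K'-3)}s_0/8.
\]
The difference $K-K'$ does not depend on $K$, so (i) holds for large $K$.
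\end{proof}

\subsection{The length of a path to the boundary}
\begin{proposition}\label{prop:block}
There are $\beta\in(0,1)$ and $c>0$ such that, for large $u$, every path in $\Omega_1$ from depth at most $e^{-u}$ to depth at least $e^{-\beta u}$ has length at least $c/\log u$.
\end{proposition}

\begin{proof}
Choose $\sigma$ and $\beta$ so small that $(1-8\sigma)(1-\beta)>1/(1+\alpha)$. Take $K$ as in Proposition~\ref{prop:gain}, and so large that $K_1=K+2b$ satisfies $(1-6\sigma)K\ge(1-7\sigma)K_1+1$. Put
\[
\lambda_i=e^{-u}u^{iK_1},\qquad I=\Bigl\lfloor\frac{(1-\beta)u}{K_1\log u}\Bigr\rfloor.
\]
Suppose that the path has length less than $c/\log u$, and let $p_0$ be its initial point. Given $p_i$ of depth at most $\lambda_i$, with $i<I$, follow the path until either the depth equals $\lambda_iu^K$ or the length traveled from $p_i$ equals $c_2/u$. Call the resulting point $p_{i+1}$. It exists because $\lambda_iu^K<e^{-\beta u}$. The step is \emph{good} in the first case and \emph{bad} otherwise. If $c$ is small, at most $\sigma I/2$ steps are bad.

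Put $X_i=\log(1/s(p_i,\lambda_i))\ge0$. Corollary~\ref{cor:compare} gives
\[
s(p_{i+1},\lambda_{i+1})\ge\tfrac14s(p_i,\lambda_iu^K).
\]
Consider the increasing function $\Xi(X)=X+4K_1\min\{X,2\log^2u\}$. In a bad step, $\Xi(X_i)$ increases by at most a constant. In a good step it decreases by at least $(1-7\sigma)K_1\log u$, whichever alternative of Proposition~\ref{prop:gain} holds. By \eqref{eq:trivial}, $\Xi(X_0)\le u/(1+\alpha)+o(u)$. Therefore
\[
0\le\Xi(X_I)\le\frac u{1+\alpha}-(1-8\sigma)(1-\beta)u+o(u).
\]
The right-hand side is negative for large $u$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:two} and~\ref{thm:corank}]
Suppose that $\Omega$ is not Kobayashi complete. Join the terms of a rapidly Cauchy subsequence of a nonconvergent Cauchy sequence. This gives a path of finite Kobayashi length. Its Euclidean length is finite too, since $\Omega$ is bounded, so it converges to a point $q\in\partial\Omega$.

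If $q$ is admissible, apply Proposition~\ref{prop:block} with $u=\beta^{-j}$ to disjoint arcs of the path, for all large $j$. By \eqref{eq:loc}, the length is at least $\sum_jc/j=\infty$, a contradiction.

Otherwise $\partial\Omega$ is smooth and $q$ has finite type. By a lemma of Bell \cite{Bell}, there is a smoothly bounded pseudoconvex domain $\Omega'\subset\Omega$ of finite type which coincides with $\Omega$ near $q$. As in \eqref{eq:loc}, $\kappa_{\Omega'}\le C\kappa_\Omega$ near $q$. So a tail of the path has finite length in $\Omega'$, contrary to the completeness of $\Omega'$ \cite[Theorem~1.1]{E}.

Finally, suppose that all boundary points are admissible. Cover $\partial\Omega$ by finitely many charts. A path of small Kobayashi length which starts near the boundary stays in one of them. Hence, after decreasing $\beta$, every path from $\{\delta_\Omega=e^{-u}\}$ to $\{\delta_\Omega=e^{-\beta u}\}$ has Kobayashi length at least $c/\log u$ for large $u$. Summing over $u=\beta^{-j}\le\log(1/\delta_\Omega(P))$ gives \eqref{eq:rate}.
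\end{proof}

\section{The domain with incomplete Carath\'eodory distance}\label{sec:car}
We now prove Theorem~\ref{thm:car}. The domain has wells on a sequence of circles shrinking to $z=0$. The wells on the $n$th circle make one block of the Hartogs series of any bounded holomorphic function small at $z=0$.

\subsection{The subharmonic potential}
Fix a smooth convex nondecreasing function $\chi$ on $\R$ with $\chi(x)=0$ for $x\le-1$ and $\chi(x)=x$ for $x\ge1$. For $n\ge2$ put
\[
M_n=\lceil n^{1/4}\rceil,\qquad K_2=1,\quad K_{n+1}=M_nK_n,\qquad b_n=4^{-n},
\]
and
\[
g_n=\chi(n+\log|p_n|)-n,\qquad p_n(z)=1-(z/b_n)^{M_n}.
\]
Each $g_n$ is smooth and subharmonic on $\C$. It equals $-n$ near the zeros of $p_n$, and it equals the harmonic function $\log|p_n|$ on $D(0,b_n/2)$.

Where $|p_n|\ge e^{-n-1}$, the distance to the zeros of $p_n$ is at least $cb_ne^{-n}/M_n$. Hence the $C^k$ norm of $g_n$ on any fixed compact set is $e^{O(n)}$ for each $k$. Since $K_{n+1}\ge(n!)^{1/4}$, the function
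\[
\phi=\sum_{n\ge2}\frac{g_n}{M_nK_{n+1}}
\]
is smooth and subharmonic, and $\phi(0)=0$. Define
\[
\Omega=\{(z,w)\in\C^2:|w|^2e^{2\phi(z)}+\chi(|z|^2-2)<1\}.
\]
The defining function is smooth and plurisubharmonic, and its gradient does not vanish on the boundary. The domain is bounded, and over $|z|<1$ it is given by $|w|e^{\phi(z)}<1$.

On $D(0,2b_n)$ the terms of $\phi$ with index $j<n$ are harmonic. Write their sum as $\Ree H_n$, with $H_n$ holomorphic and $H_n(0)=0$. For $j\ge n$ we have $g_j\le CM_j(j-n+1)$ on this disc. Since $K_{j+1}\ge2K_j$, it follows for large $n$ that
\begin{align}
\phi-\Ree H_n&\le\frac C{K_{n+1}}&&\text{on }D(0,2b_n),\label{eq:upper}\\
\phi-\Ree H_n&\le-\frac n{2M_nK_{n+1}}&&\text{at the zeros of }p_n.\label{eq:wells}
\end{align}

\subsection{Bounded holomorphic functions}
Let $F:\Omega\to\D$ be holomorphic, with Hartogs series $\sum_ka_k(z)w^k$. Its de la Vall\'ee Poussin means
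\[
A_KF=\sum_{k<2K}\min\{1,2-k/K\}\,a_k(z)w^k
\]
are bounded by $3$ on $\Omega$. Put $F_n=A_{K_{n+1}}F-A_{K_n}F$. This is a polynomial in $w$ whose exponents lie between $K_n$ and $2K_{n+1}$. For $|z|<1$ and $x=|w|e^{\phi(z)}$, the maximum principle gives
\[
|F_n(z,w)|\le6x^{K_n}\quad(x\le1),\qquad |F_n(z,w)|\le6x^{2K_{n+1}}\quad(x\ge1).
\]

Fix $|w|\le1$, and put $G(z)=F_n(z,we^{-H_n(z)})$. By \eqref{eq:upper}, $|G|\le C$ on $D(0,2b_n)$. By \eqref{eq:wells}, $|G|\le6e^{-n/(2M_n^2)}$ at the zeros of $p_n$. The average of $G$ over these zeros is $\sum_{j\ge0}G_{jM_n}b_n^{jM_n}$, where the $G_i$ are the Taylor coefficients of $G$ at $0$. Cauchy's estimates now give
\[
|F_n(0,w)|=|G(0)|\le\eps_n:=6e^{-n/(2M_n^2)}+C2^{-M_n}
\]
for large $n$. The numbers $\eps_n$ are summable and do not depend on $F$.

The polynomial $A_{K_n}F(0,\cdot)$ has degree less than $2K_n$ and is bounded by $3$ on $\D$. By Bernstein's inequality, for $w,w'\in\D$ and all large $n$,
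\[
|F(0,w)-F(0,w')|\le6K_n|w-w'|+2\sum_{j\ge n}\eps_j.
\]
Thus the functions $F(0,\cdot)$ are uniformly equicontinuous on $\D$. Taking the supremum over those $F$ with $F(0,w')=0$, we see that $c_\Omega((0,w),(0,w'))\to0$ uniformly as $|w-w'|\to0$. In particular, the sequence $(0,1-1/j)$ is Carath\'eodory-Cauchy. It tends to $(0,1)\in\partial\Omega$. In a bounded domain, Carath\'eodory convergence implies Euclidean convergence, so the sequence has no limit in $\Omega$. This proves Theorem~\ref{thm:car}.\qed

\begin{thebibliography}{99}
\bibitem{AW} H. Alexander and J. Wermer, \emph{Polynomial hulls with convex fibers}, Math. Ann. \textbf{271} (1985), 99--109.
\bibitem{BF} E. Bedford and J. E. Forn\ae ss, \emph{A construction of peak functions on weakly pseudoconvex domains}, Ann. of Math. \textbf{107} (1978), 555--568.
\bibitem{Bell} S. Bell, \emph{Differentiability of the Bergman kernel and pseudo-local estimates}, Math. Z. \textbf{192} (1986), 467--472.
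\bibitem{Catlin} D. Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. \textbf{200} (1989), 429--466.
\bibitem{E14} A. Edigarian, \emph{On Carath\'eodory completeness in $\C^n$}, arXiv:1402.6095.
\bibitem{Ebal} A. Edigarian, \emph{A two-dimensional counterexample for Kobayashi completeness of balanced domains}, arXiv:2609.07697.
\bibitem{E} A. Edigarian, \emph{Kobayashi completeness of pseudoconvex domains: finite type and a smooth counterexample}, arXiv:2610.28833.
\bibitem{FL} J. E. Forn\ae ss and L. Lee, \emph{Asymptotic behavior of the Kobayashi metric in the normal direction}, Math. Z. \textbf{261} (2009), 399--408.
\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{Smooth pseudoconvex domains in $\C^2$ for which the corona theorem and $L^p$ estimates for $\bar\partial$ fail}, Complex Analysis and Geometry, Plenum, New York, 1993, 209--222.
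\bibitem{Fu} S. Fu, \emph{The Kobayashi metric in the normal direction and the mapping problem}, Complex Var. Elliptic Equ. \textbf{54} (2009), 303--316.
\bibitem{Graham} I. Graham, \emph{Boundary behavior of the Carath\'eodory and Kobayashi metrics on strongly pseudoconvex domains in $\C^n$ with smooth boundary}, Trans. Amer. Math. Soc. \textbf{207} (1975), 219--240.
\bibitem{Har} P. S. Harrington, \emph{The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries}, Math. Res. Lett. \textbf{15} (2008), 485--490.
\bibitem{PZ} P. Pflug and W. Zwonek, \emph{Boundary behavior of the Kobayashi--Royden metric in smooth pseudoconvex domains}, arXiv:0909.5604.
\bibitem{Sibony} N. Sibony, \emph{Prolongement des fonctions holomorphes born\'ees et m\'etrique de Carath\'eodory}, Invent. Math. \textbf{29} (1975), 205--230.
\bibitem{Sl86} Z. S\l odkowski, \emph{Polynomially convex hulls with convex sections and interpolating spaces}, Proc. Amer. Math. Soc. \textbf{96} (1986), 255--260.
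\bibitem{Sl89} Z. S\l odkowski, \emph{Polynomial hulls in $\C^2$ and quasicircles}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{16} (1989), 367--391.
\bibitem{Tsuji} M. Tsuji, \emph{Potential Theory in Modern Function Theory}, Maruzen, Tokyo, 1959.
\end{thebibliography}
\end{document}
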